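\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}

\title{Chow motives of crepant resolutions\\ of reductive quotients and other conical singularities}
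\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wang's $K$-equivalence conjecture predicts that any two crepant resolutions of a projective variety have isomorphic Chow motives. We prove this, with rational coefficients and in every dimension, for varieties with reductive quotient singularities. These include all GIT quotients of smooth varieties. The resolutions are only assumed to be projective: they need not be semismall, be GIT quotients themselves, or be connected by flops between smooth varieties. We also show that their fibres have Tate motives. The same method proves the conjecture for Schubert singularities and for Brieskorn--Pham singularities. The main tool is a theorem on smooth Calabi--Yau varieties that are projective over a cone: the motive of the central fibre is generated by the motives of the fixed loci of roots of unity in its complement.

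\noindent{\it 2020 Mathematics Subject Classification 14C15, 14E15, 14L30}
\end{abstract}

\section*{Introduction}

A singular variety may have many crepant resolutions, and they are expected to share most of their invariants. They are $K$-equivalent, meaning that their canonical divisors agree on a common resolution. By Kontsevich's motivic integration \cite{DL} they have the same class in a completion of the Grothendieck ring of varieties, hence the same Hodge numbers; see \cite{SS} for integral cohomology. Wang \cite{Wang} conjectured that this coincidence comes from an algebraic correspondence. In its motivic form \cite{FW,LLW}, the conjecture says that $K$-equivalent smooth projective varieties have isomorphic Chow motives. In particular their Chow groups should agree.

The conjecture has been checked in several situations where a suitable correspondence can be written down. Lee, Lin and Wang \cite{LLW} treated ordinary flops, Fu and Wang \cite{FW} certain stratified Mukai flops, and Rie\ss\ \cite{Riess} birational hyper-K\"ahler varieties. De Cataldo and Migliorini \cite{dCM} computed the motive of a semismall resolution. For the varieties attached to simple $K$-equivalences, see \cite{roofs}.

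In general no such correspondence is available. One can instead try to pass from an equality of classes to an isomorphism, as in G\"ottsche's discussion in \cite{Gottsche}. This is a cancellation problem, and it can be solved for motives that are finite-dimensional in the sense of Kimura \cite{Kimura}. The difficulty is to prove finite-dimensionality for a resolution of which one has no explicit description.

In the first section we overcome this difficulty for resolutions of a cone. Theorem \ref{cone} shows that the motive of the fibre over the vertex is generated by motives that live away from the vertex. Its proof lets a root of unity travel around the circle and composes the restriction maps of the successive fixed loci. This is an algebraic counterpart of the continuation maps used in Floer theory by McLean and Ritter \cite{MR} and by Ritter and \v Zivanovi\'c \cite{RZ}. The bookkeeping of weights is of the kind found in Bott and Taubes \cite{BT}. Theorem \ref{compare} then compares two resolutions whose fibres are finite-dimensional, by a gluing argument close to that of Wildeshaus \cite{Wildeshaus}.

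In the second section we apply Theorem \ref{cone} inductively along a stratification. The main case is Proposition \ref{reductive}. It implies that, for a representation $V$ of a reductive group $G$, the fibres of every projective crepant resolution of $V\git G$ have Tate motives. For symplectic resolutions, a related statement on the cohomology of the fibres was obtained by Kaledin \cite{Kaledin} by quantization.

The third section contains the main result, Theorem \ref{main}: \emph{if $X$ has reductive quotient, Schubert or Brieskorn--Pham singularities, then all projective crepant resolutions of $X$ have the same rational motive over $X$.} When $X$ is projective, their Chow motives are therefore isomorphic. We do not prove the conjecture for arbitrary $K$-equivalences, and the isomorphisms we construct are not canonical.

\paragraph{Notations.}
Varieties are reduced and quasi-projective, over $\C$ unless another field is named. Fibres and fixed loci carry their reduced structure. Chow groups and motives have rational coefficients. A \emph{crepant resolution} of a normal variety $X$ with $K_X$ $\Q$-Cartier is a projective birational morphism $\pi:Y\to X$ with $Y$ smooth and $K_Y=\pi^*K_X$.

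We write $\DM(S)$ for the category of constructible Beilinson motives over $S$ \cite{CD}, and $\LL=\one(-1)[-2]$. For $f:T\to S$ we put $M_c(T/S)=f_!\one$, omitting $S$ when it is the base field. Tensor signs before $\LL$ are omitted. For a family $\mathcal S$ of objects, $\langle\mathcal S\rangle$ is the smallest thick triangulated subcategory containing $\mathcal S$ and stable under Tate twists. A variety $T$ is \emph{Tate} if $M_c(T)\in\langle\one\rangle$. We use the following standard facts \cite{CD,Bondarko1,Bondarko2,Hebert}.
\begin{itemize}
\item[(M1)] For $Z\subset T$ closed there is a triangle $M_c(T\setminus Z)\to M_c(T)\to M_c(Z)\to$. An $\A^a$-bundle over $T$ has motive $M_c(T)\LL^a$. The motive of a quotient of $T$ by a finite group is a summand of $M_c(T)$.
\item[(M2)] Chow motives over a field $k$ form a full subcategory of $\DM(k)$ with the same Grothendieck group. For $P,Q$ smooth projective and connected, $h(P)=M_c(P)$ and
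\[
\Hom\big(h(P)\LL^a,h(Q)\LL^b\big)=\CH^{\dim P+a-b}(P\times Q).
\]
For Chow motives $N,N'$ we have $\Hom(N,N'[1])=0$. If $\mathcal S$ consists of Chow motives, every Chow motive in $\langle\mathcal S\rangle$ is a summand of a finite sum of objects $N\LL^a$ with $N\in\mathcal S$.
\item[(M3)] $\DM(S)$ carries a weight structure. The motive $M_c(Y/S)$ has weight $0$ if $Y$ is smooth over $\C$ and projective over $S$. For a closed immersion $i$, the functor $i^*$ preserves weights $\le0$ and $i^!$ preserves weights $\ge0$.
\item[(M4)] (Continuity.) Morphisms between stalks at a point $x\in S$ are the colimit of the morphisms over dense open subsets of $\overline{\{x\}}$. The same holds for an algebraic extension of fields and its finite subextensions.
\end{itemize}

\section{Calabi--Yau varieties over a cone}

\subsection*{Statement of the results}

A \emph{cone} is the spectrum $C$ of a finitely generated, non-negatively graded domain whose degree zero part is $\C$. The group $\Gm$ acts on $C$, and $t\cdot x$ tends to the vertex $0$ as $t\to0$.

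Let $Y$ be a smooth connected variety with a $\Gm$-action, and let $\pi:Y\to C$ be projective and equivariant. Put $Y_0=\pi^{-1}(0)$. Every orbit in $Y$ has a limit as $t\to0$. The points whose orbit has a limit as $t\to\infty$ are exactly those of $Y_0$. We consider the condition
\begin{itemize}
\item[$(\star)$] the sum of the weights of $\Gm$ on $T_yY$ is the same non-zero integer $w$ at every fixed point $y$.
\end{itemize}
It holds for every equivariant crepant resolution of a cone of positive dimension, by Lemma \ref{star}.

\begin{thm}\label{cone}
Assume that $\pi:Y\to C$ satisfies $(\star)$. Let $\varphi$ be an automorphism of $Y$ of finite order which commutes with $\Gm$. Then $M_c(Y^\varphi)$ and $M_c(Y_0^\varphi)$ are Chow motives, and they belong to
\[
\big\langle\, M_c\big(Y^{\varphi\zeta}\setminus Y_0\big)\ :\ \zeta\in\Gm \text{ a root of unity}\,\big\rangle .
\]
\end{thm}

We are mostly interested in $\varphi=\mathrm{id}$, but the general case is needed for induction. The theorem will be used to check the hypothesis of the next result.

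\begin{thm}\label{compare}
Let $Y\to X$ and $Y'\to X$ be crepant resolutions. Assume that $M_c(Y_x)$ and $M_c(Y'_x)$ are finite-dimensional Chow motives for every closed point $x\in X$. Then $M_c(Y/X)\simeq M_c(Y'/X)$ in $\DM(X)$.
\end{thm}

\subsection{Proof of Theorem \ref{cone}}

We begin with a form of the Bia\l ynicki-Birula decomposition.

\begin{lemma}\label{BB}
Let $T\subset Y$ be a smooth, closed, $\Gm$-stable subvariety. For a connected component $F$ of $T^{\Gm}$, let $a_F$ and $b_F$ be the numbers of positive and negative weights of the tangent space of $T$ along $F$. Then
\[
M_c(T)\simeq\bigoplus_F h(F)\LL^{a_F},\qquad M_c(T\cap Y_0)\simeq\bigoplus_F h(F)\LL^{b_F}.
\]
\end{lemma}

\begin{proof}
Each $F$ is smooth, and it is projective because it is closed in $Y_0$. Let $T_F^+$ be the set of points of $T$ with limit in $F$ as $t\to0$, and define $T_F^-$ likewise for $t\to\infty$. By \cite{BB,Hesselink2} these are bundles of affine spaces over $F$, of ranks $a_F$ and $b_F$. We have $T=\coprod T_F^+$ and $T\cap Y_0=\coprod T_F^-$.

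Choose an equivariant immersion $T\subset\PP(W)$ \cite{Sumihiro}, and let $W=\bigoplus W_m$ be the weight decomposition. The attracting sets of the $\PP(W_m)$ are the successive differences of a filtration of $\PP(W)$ by closed subsets. The trace of such a set on $T$ is the union of the $T_F^+$ with $F\subset\PP(W_m)$, and each of these is open and closed in the union. By (M1), $M_c(T)$ is an iterated extension of the $h(F)\LL^{a_F}$. The extensions split by (M2). The same argument with repelling sets applies to $T\cap Y_0$.
\end{proof}

Let $\mathcal T$ be the subcategory displayed in Theorem \ref{cone}. For $s\in\Q$ put $\psi_s=\varphi\, e^{2\pi is}$. This automorphism has finite order, so $Y^{\psi_s}$ is smooth. The fixed locus of $\Gm$ in $Y^{\psi_s}$ is $(Y^\varphi)^{\Gm}$, which does not depend on $s$. From now on $F$ runs through its connected components.

At a point of $F$, diagonalize $\varphi$ and $\Gm$ simultaneously on the tangent space of $Y$. Let $e^{2\pi i\theta_j}$, with $\theta_j\in\Q$, be the eigenvalues of $\varphi$, and let $w_j$ be the corresponding weights. By $(\star)$ we have $\sum w_j=w$. Writing $\{\cdot\}$ for the fractional part, define for real $s$
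\begin{equation}\label{nu}
\nu_F(s)=\sum_j\{\theta_j+sw_j\}-sw=\sum_j\theta_j-\sum_j\lfloor\theta_j+sw_j\rfloor,
\qquad n_F(s)=\lfloor\nu_F(s)\rfloor .
\end{equation}
Let $a_F(s)$ be the number of $j$ with $\theta_j+sw_j\in\Z$ and $w_j>0$. Let $b_F(s)$ be the number of $j$ with $\theta_j+sw_j\in\Z$ and $w_j<0$. For rational $s$, these are the integers of Lemma \ref{BB} for $Y^{\psi_s}$. The functions $n_F$ have three properties.
\begin{enumerate}
\item[(i)] $n_F$ is locally constant outside a discrete set of rational numbers, and its one-sided limits are
\[
n_F(s-)=n_F(s)+a_F(s),\qquad n_F(s+)=n_F(s)+b_F(s).
\]
\item[(ii)] $n_F(s+m)=n_F(s)-mw$ for $m\in\Z$.
\item[(iii)] For rational $s$, the integer $n_F(s)$ depends only on the connected component $T$ of $Y^{\psi_s}$ which contains $F$. We denote it by $n_T(s)$.
\end{enumerate}
The first two follow from the second expression in \eqref{nu}. The third follows from the first expression. Indeed, the eigenvalues of $\psi_s$ on the tangent space of $Y$ are constant along $T$, and $w$ is independent of $F$.

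For $s\in\Q$ put $N^{\pm}(s)=\bigoplus_F h(F)\LL^{n_F(s\pm)}$. By (i), (iii) and Lemma \ref{BB},
\[
N^-(s)\simeq\bigoplus_T M_c(T)\LL^{n_T(s)},\qquad
N^+(s)\simeq\bigoplus_T M_c(T\cap Y_0)\LL^{n_T(s)},
\]
where $T$ runs through the components of $Y^{\psi_s}$. Restriction from $T$ to $T\cap Y_0$ thus gives a morphism
\[
r_s:N^-(s)\longrightarrow N^+(s).
\]
Its fibre is $\bigoplus_T M_c(T\setminus Y_0)\LL^{n_T(s)}$, which lies in $\mathcal T$.

Let $m$ be a positive integer. Let $0=s_0<s_1<\dots<s_l=m$ be rational numbers which include all discontinuities of the $n_F$ in $[0,m]$. Then $N^+(s_j)=N^-(s_{j+1})$, so we may form
\[
r=r_{s_l}\circ\dots\circ r_{s_0}:\ N^-(0)\longrightarrow N^+(m)=N^+(0)\LL^{-mw}.
\]
By the octahedral axiom, the fibre of $r$ lies in $\mathcal T$.

Since $w\neq0$, the formula in (M2) shows that $\Hom(N^-(0),N^+(0)\LL^{-mw})=0$ for $m$ large. For such $m$ we have $r=0$, and the fibre of $r$ is $N^-(0)\oplus N^+(m)[-1]$. Hence every $h(F)$ lies in $\mathcal T$. Lemma \ref{BB}, applied to $Y^\varphi$, completes the proof. \qed

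\begin{remark}
The weight sum has to be constant. Blow up the origin of $\A^3$, and then a smooth cubic curve in the exceptional plane. The loci $Y^\zeta\setminus Y_0$ are empty or equal to $\A^3\setminus\{0\}$, so they are Tate. However, the motive of $Y_0$ contains a twist of the $h^1$ of the cubic.
\end{remark}

\subsection{Proof of Theorem \ref{compare}}

Numerical motives over a field form a semisimple category with finite-dimensional Hom spaces \cite{Jannsen}. A numerically trivial endomorphism of a finite-dimensional Chow motive is nilpotent \cite[Prop.~7.5]{Kimura}. These two facts have the following consequences for finite-dimensional Chow motives:
\begin{itemize}
\item every endomorphism is killed by a non-zero rational polynomial;
\item two motives which are numerically isomorphic are isomorphic;
\item direct summands can be cancelled.
\end{itemize}

\begin{lemma}\label{class}
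Let $T,T'$ be varieties over a field $k$ of characteristic zero, with the same class in the dimensional completion of $K_0(\mathrm{Var}_k)[\LL^{-1}]$. If $M_c(T)$ and $M_c(T')$ are finite-dimensional Chow motives, then they are isomorphic.
\end{lemma}

\begin{proof}
By (M1) and (M2), $M_c$ induces a homomorphism from $K_0(\mathrm{Var}_k)[\LL^{-1}]$ to the Grothendieck group of numerical motives. Let $N$ be a simple numerical motive, say a summand of $h(Q)\LL^b$. Taking the multiplicity of $N$ gives an additive map $\mu_N:K_0(\mathrm{Var}_k)[\LL^{-1}]\to\Z$.

By hypothesis and resolution of singularities, $[T]-[T']$ is an integral combination of classes $[P]\LL^{a}$ with $P$ smooth projective and $\dim P+a<b$. For these, $\Hom(h(P)\LL^a,h(Q)\LL^b)=0$ by (M2), so $\mu_N$ vanishes on them. Thus $M_c(T)$ and $M_c(T')$ are numerically isomorphic, and hence isomorphic.
\end{proof}

\begin{lemma}\label{glue}
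Let $M,M'\in\DM(X)$ have weight $0$. Suppose that, for every point $x$ of the scheme $X$, the stalks $M_x$ and $M'_x$ are isomorphic finite-dimensional Chow motives. Then $M\simeq M'$.
\end{lemma}

\begin{proof}
We first show that every endomorphism $u$ of $M$, or of $M'$, is killed by a non-zero polynomial. We prove this for the restriction of $u$ to a closed subset $Z$, by noetherian induction on $Z$. At a generic point of $Z$, the stalk of $u$ is killed by a polynomial $P$. By (M4), $P(u)$ vanishes on a non-empty open subset $j:O\to Z$. By induction, some $Q(u)$ vanishes on $Z\setminus O$. Then $Q(u)|_Z$ factors through $j_!j^*(M|_Z)$, on which $P(u)$ is zero. So $(PQ)(u)|_Z=0$.

We now argue by noetherian induction on the closure $Z$ of the common support of $M$ and $M'$. The support is constructible by (M4), and if it is empty then $M=M'=0$. Both objects are direct images of objects of weight $0$ on $Z$, so we may work on $Z$.

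Let $\eta$ be a generic point of $Z$, and choose mutually inverse isomorphisms between $M_\eta$ and $M'_\eta$. They extend to an open neighbourhood of $\eta$; let $i$ be the inclusion of its complement. By (M3),
\[
\Hom(i^*M,i^!M'[1])=\Hom(i^*M',i^!M[1])=0 .
\]
So they extend further to morphisms $f:M\to M'$ and $g:M'\to M$.

Choose a polynomial $t^aP(t)$, with $P(0)\ne0$, which kills both $gf$ and $fg$. Choose $e\in\Q[t]$ with $e\equiv0$ modulo $t^a$ and $e\equiv1$ modulo $P$. The idempotents $e(gf)$ and $e(fg)$ give decompositions $M=M_1\oplus M_2$ and $M'=M_1'\oplus M_2'$, where $M_1$ and $M_1'$ are their images. The maps $f$ and $g$ respect these decompositions. Moreover $gf$ is invertible on $M_1$ and $fg$ is invertible on $M_1'$. Hence $M_1\simeq M_1'$.

By cancellation, $M_2$ and $M_2'$ have isomorphic stalks. On $(M_2)_\eta$ the map $gf$ is both nilpotent and the identity, so $(M_2)_\eta=0$. The closure of the support of $M_2$ is therefore smaller than $Z$, and $M_2\simeq M_2'$ by induction.
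\end{proof}

To prove the theorem we apply Lemma \ref{glue} to $M_c(Y/X)$ and $M_c(Y'/X)$. Let $x$ be any point of $X$, with residue field $k$. The two stalks at $x$ are $M_c(Y_x)$ and $M_c(Y'_x)$.

We first check that they are finite-dimensional Chow motives. All our varieties and morphisms are defined over a countable algebraically closed subfield $k_0\subset\C$. There is a $k_0$-isomorphism $\bar k\simeq\C$, and it identifies the geometric fibre at $x$ with a closed fibre, as in \cite[Lemma 2.1]{Vial}. So $M_c(Y_x)$ becomes a finite-dimensional Chow motive over $\bar k$. By (M4) this already happens over a finite Galois extension $k'$ of $k$. The direct image to $k$ of a finite-dimensional Chow motive over $k'$ is again a finite-dimensional Chow motive, and $M_c(Y_x)$ is a summand of such a direct image. The same applies to $Y'_x$.

Next choose a common resolution $W$ of $Y$ and $Y'$ over $X$. Crepancy gives $K_{W/Y}=K_{W/Y'}$; call this divisor $D$. Extend scalars to $k$, so that $x$ becomes a rational point. By the change of variables formula \cite[Lemma 3.3]{DL}, both $[Y_x]$ and $[Y'_x]$ are equal, up to the same power of $\LL$, to the motivic integral of $\LL^{-\mathrm{ord}\,D}$ over the arcs of $W_k$ centred in $W_x$. This equality holds in the completed Grothendieck ring. By Lemma \ref{class} the two stalks are isomorphic. \qed

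\section{Applications to fibres of crepant resolutions}

In \S2.1 we show that a crepant resolution of a conical singularity is locally pulled back from an equivariant resolution of the cone. In \S\S2.2 and 2.3 we combine this with Theorem \ref{cone} for three families of cones.

\subsection{Rigidity of crepant resolutions}

\begin{lemma}\label{star}
An equivariant crepant resolution $\pi:Y\to C$ of a cone of positive dimension satisfies $(\star)$.
\end{lemma}

\begin{proof}
Choose $r>0$ with $rK_C$ Cartier. The natural isomorphism $\omega_Y^{\otimes r}\simeq\pi^*\cO(rK_C)$ is equivariant, and all fixed points lie over the vertex. So the weight sum is constant. Consider the fixed component whose attracting set is dense. It has no negative weight. It has a positive weight because the action is not trivial. Hence $w>0$.
\end{proof}

\begin{proposition}\label{rigid}
Let $C$ be a normal cone, $f:U\to C$ a smooth morphism with $U$ connected, and $E$ a connected component of $f^{-1}(0)$. Let $\pi:Y\to U$ be a crepant resolution.
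\begin{enumerate}
\item There are an equivariant crepant resolution $Y_C\to C$ and an open neighbourhood $U'$ of $E$ such that $Y|_{U'}\simeq U'\times_CY_C$ over $U'$. If $f$ is the identity, one can take $U'=C$.
\item Suppose that an automorphism $\varphi$ of finite order acts compatibly on $Y$, $U$ and $C$, preserves $E$, and commutes with $\Gm$ on $C$. Then $\varphi$ lifts to $Y_C$, and the isomorphism in 1 is $\varphi$-equivariant near $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
The variety $U$ has canonical singularities, which are rational by \cite{Elkik}. Choose an equivariant projective resolution $\widetilde C\to C$, and let $Z$ be its fibre over $0$. Put $\widetilde U=U\times_C\widetilde C$, with projections $\rho:\widetilde U\to U$ and $p:\widetilde U\to\widetilde C$.

Every prime divisor of $Y$ has discrepancy zero over $U$. A divisor which is exceptional over the smooth variety $\widetilde U$ has positive discrepancy over $U$. So every prime divisor of $Y$ appears on $\widetilde U$. Let $A$ be a $\pi$-ample divisor and let $\widetilde A$ be its pull-back under $\widetilde U\dashrightarrow Y$. Then $\pi_*\cO(mA)=\rho_*\cO(m\widetilde A)$ for all $m\geq0$, and
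\begin{equation}\label{proj}
Y=\Proj_U\bigoplus_{m\ge0}\rho_*\cO(m\widetilde A).
\end{equation}

We have $\rho^{-1}(E)=E\times Z$. The Chern class of $\cO(\widetilde A)$ on $\{e\}\times Z$ does not depend on $e\in E$. We claim that a multiple of it comes from a line bundle on $\widetilde C$. Scaling retracts $\widetilde C$ into arbitrarily small neighbourhoods of $Z$, so $H^2(\widetilde C,\Q)\to H^2(Z,\Q)$ is an isomorphism. As $\widetilde C$ is smooth and $Z$ is projective, both sides are pure of weight $2$. They are therefore quotients of the $H^2$ of a smooth projective compactification of $\widetilde C$. Our class has type $(1,1)$, so it lifts to a Hodge class on the compactification. The Lefschetz $(1,1)$-theorem proves the claim.

After replacing $A$ by a multiple, we thus have a line bundle $\mathcal A$ on $\widetilde C$ such that
\[
\mathcal B=\cO(\widetilde A)\otimes p^*\mathcal A^{-1}
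\]
has zero integral Chern class on every $\{e\}\times Z$. Since $R^1\rho_*\cO=0$, the exponential sequence shows that $\mathcal B$ is analytically trivial near each of these fibres. Hence, over a Zariski neighbourhood $U'$ of $E$, the sheaf $\rho_*\mathcal B$ is invertible and $\rho^*\rho_*\mathcal B=\mathcal B$. When $f$ is the identity we simply take $\mathcal A=\cO(\widetilde A)$ and $U'=C$. By \eqref{proj} and flat base change,
\[
Y|_{U'}\simeq U'\times_C\Proj R,\qquad R=\bigoplus_{m\ge0}H^0(\widetilde C,\mathcal A^{m}).
\]

The bundle $\mathcal A$ can be $\Gm$-linearized \cite{Sumihiro}, and then each summand of $R$ is a finite graded $\cO(C)$-module. By flat descent, $R$ is a finitely generated algebra over the neighbourhood $f(U')$ of the vertex. By the graded Nakayama lemma it is finitely generated over $C$. So $Y_C=\Proj R$ is projective and equivariant over $C$. It is a crepant resolution over $f(U')$ by smooth descent, and hence over all of $C$ by scaling. This proves 1.

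In the situation of 2, shrink $U'$ so that it is $\varphi$-stable. The birational self-map $\varphi$ of $Y_C$ becomes a morphism after composition with the smooth map $U'\times_CY_C\to Y_C$. So it is a morphism over $f(U')$. It commutes with $\Gm$, so it is a morphism everywhere, and it is an automorphism because it has finite order. The isomorphism in 1 is $\varphi$-equivariant because it is so generically.
\end{proof}

\subsection{Reductive quotients}

Reductive groups need not be connected. For a representation $V$ of a reductive group $G$, the quotient $V\git G$ is a normal cone under scalar multiplication. We write $\cN(G,V)\subset V$ for the null cone, that is, the fibre over the vertex.

\paragraph{Two lemmas.}

\begin{lemma}\label{torsor}
Let $E\to B$ be a torsor under a reductive group $A$. If $E$ is Tate, then $B$ is Tate. The converse holds if $A$ is a product of general linear groups.
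\end{lemma}

\begin{proof}
Suppose first that $A=\Gm$. By (M1), $M_c(E)$ is the fibre of the first Chern class $c:M_c(B)\LL\to M_c(B)$. The fibre of $c^n$ therefore lies in $\langle M_c(E)\rangle$. For $n$ large we have $c^n=0$, since the torsor is trivial on a finite open cover. Hence $\langle M_c(E)\rangle=\langle M_c(B)\rangle$.

In general, let $P$ be a Borel subgroup of $A^\circ$, with unipotent radical $P_u$. Consider
\[
E\longrightarrow E/P_u\longrightarrow E/P\longrightarrow B .
\]
The first map is a bundle of affine spaces and the second is a tower of $\Gm$-torsors. So $\langle M_c(E)\rangle=\langle M_c(E/P)\rangle$. The third map is smooth, projective and surjective, and a power of a relatively ample class splits off $M_c(B)$ from $M_c(E/P)$. If $A$ is a product of general linear groups, the third map is a tower of projective bundles, which gives the converse.
\end{proof}

\begin{lemma}\label{null}
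Every null cone $\cN(G,V)$ is Tate.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected, and we argue by induction on its rank. In rank zero the null cone is a point.

We use the Hesselink stratification \cite{Hesselink1}, \cite[\S\S12--13]{Kirwan}. It filters $\cN(G,V)\setminus\{0\}$ by closed subsets whose successive differences have the form $G\times^P\Omega$, with $P$ parabolic. Here $\Omega$ is the product of a vector space with $W\setminus\cN(G',W)$, for a representation $W$ of a reductive group $G'$ of smaller rank. By induction $\Omega$ is Tate. The bundle $G\times^P\Omega\to G/P$ is trivial over each Bruhat cell, so its total space is Tate.
\end{proof}

\paragraph{Slices along a stratum.}
Let $V$ be a representation of a reductive group $\Gamma$ with Lie algebra $\fg$, and let $q:V\to V\git\Gamma$ be the quotient map. For a subgroup $K$ put
\[
V_K=\{v\in V:\ \Gamma v\text{ is closed and }\Gamma_v=K\},\qquad S_K=q(V_K).
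\]
We only consider those $K$ for which $V_K\neq\emptyset$. They are reductive and form finitely many conjugacy classes. We recall three results of Luna \cite{Luna1,Luna2}; see also \cite[\S6]{PV}.
\begin{itemize}
\item[(L1)] The $S_K$ form a stratification of $V\git\Gamma$. The map $V_K\to S_K$ is a torsor under the reductive group $N_\Gamma(K)/K$.
\item[(L2)] $V_K$ is open in the fixed space $V^K$. Its complement is the union of the $V^K\cap q^{-1}(S_{K'})$ with $K'\supsetneq K$.
\item[(L3)] If $J\subset K$ are reductive and $N$ is a representation of $K$, then $N^J\git Z_K(J)\to N\git K$ is finite. In particular $\cN(K,N)^J=\cN(Z_K(J),N^J)$.
\end{itemize}

For $v\in V_K$, the isomorphism class of the $K$-module $V/(\fg v+V^K)$ does not depend on $v$. Call it $N$, and define
\[
E_K=\big\{(v,e)\in V_K\times\Hom_K(N,V):\ V=(\fg v+V^K)\oplus e(N)\big\}.
\]
This is a non-empty open subset of a vector space. It is a bundle of affine spaces over a torsor on $V_K$ under $\Aut_K(N)$, which is a product of general linear groups. Lemma \ref{torsor} and (L1) give:
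\begin{itemize}
\item[(E)] If $V_K$ is Tate, so is $E_K$. If $B\to S_K$ is a morphism and $E_K\times_{S_K}B$ is Tate, then $B$ is Tate.
\end{itemize}

\begin{lemma}\label{slice}
Let $G\subset\Gamma$ be a normal subgroup of finite index, and put $H=K\cap G$. The map $(v,e,n)\mapsto v+e(n)$ induces a morphism
\[
\sigma:E_K\times N\git H\longrightarrow V\git G
\]
which is smooth along $E_K\times\{0\}$. Moreover $\dim N\git H=\dim V\git G-\dim S_K$, and there is a $G$-equivariant isomorphism of reduced schemes over $E_K$
\[
E_K\times_{V\git G}V\ \simeq\ E_K\times\big(G\times^H\cN(H,N)\big).
\]
\end{lemma}

\begin{proof}
Fix $(v,e)\in E_K$, and choose a complement $T$ of $(\fg v)^K$ in $V^K$. Then $V=\fg v\oplus T\oplus e(N)$, and $\dim T=\dim S_K$ by (L1). On an affine neighbourhood $E'$ of $(v,e)$, choose functions $f=(f_1,\dots,f_r)$ with independent differentials which cut out $(v+T)\times\{e\}$. Consider the $G$-morphism
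\[
G\times^H(E'\times N)\longrightarrow V\times\A^r,\qquad [g,v',e',n]\longmapsto\big(g(v'+e'(n)),\,f(v',e')\big).
\]
It is \'etale at $[1,v,e,0]$, and it maps the closed orbit of this point isomorphically onto a closed orbit. We apply Luna's fundamental lemma \cite{Luna1}. Near $(v,e,0)$, the induced map $(\sigma,f)$ on quotients is \'etale, and the square formed with the two quotient maps is cartesian. The three assertions follow.
\end{proof}

\begin{lemma}\label{strata}
The varieties $V_K$ and $E_K$ are Tate.
\end{lemma}

\begin{proof}
We use descending induction on $K$. By (L2) and (E), it is enough to show that $V^K\cap q^{-1}(S_{K'})$ is Tate for $K'\supsetneq K$.

Apply Lemma \ref{slice} to $K'$ with $G=\Gamma$, and write $N'$ for the module attached to $K'$. The base change of $V^K\cap q^{-1}(S_{K'})$ to $E_{K'}$ is $E_{K'}\times\Phi^K$, where $\Phi=\Gamma\times^{K'}\cN(K',N')$. By (E) and induction, it remains to see that $\Phi^K$ is Tate.

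Put $Z=Z_\Gamma(K)^\circ$. The tangent spaces of the smooth variety $(\Gamma/K')^K$ are spanned by the action of $\fg^K$, so its connected components are $Z$-orbits. Let $O$ be the component through $\gamma K'$. The orbit map $Z\to O$ is a torsor under a reductive group. The base change of $\Phi^K|_O$ along this map is
\[
Z\times\cN(K',N')^{J},\qquad J=\gamma^{-1}K\gamma\subset K'.
\]
The first factor is Tate by the Bruhat decomposition. The second is Tate by (L3) and Lemma \ref{null}. We conclude by Lemma \ref{torsor}.
\end{proof}

\paragraph{The induction.}

\begin{proposition}\label{reductive}
Let $V$ be a representation of a reductive group $\Gamma$. Let $G\subset\Gamma$ be a normal subgroup such that $\Gamma/G$ is finite cyclic, generated by $\varphi$. Let $\pi:Y\to C=V\git G$ be an equivariant crepant resolution to which $\varphi$ lifts. Then $Y_0^\varphi$ and $Y^\varphi$ are Tate.
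\end{proposition}

\begin{proof}
We argue by induction on $\dim C$, the case of a point being clear. By Lemma \ref{star} and Theorem \ref{cone}, it suffices to show that $Y^{\varphi\zeta}\setminus Y_0$ is Tate for every root of unity $\zeta$.

Let $\tilde\varphi\in\Gamma$ lift $\varphi$, and replace $\Gamma$ by the subgroup of $\Gamma\times\Gm$ generated by $G$ and $(\tilde\varphi,\zeta)$. This changes neither $C$ nor $Y$, and it replaces $\varphi$ by $\varphi\zeta$. So we only have to show that $Y^\varphi\setminus Y_0$ is Tate.

A point of $C$ is fixed by $\varphi$ exactly when its closed $G$-orbit is $\Gamma$-stable. The closed immersion $C^\varphi\to C/\langle\varphi\rangle=V\git\Gamma$ therefore identifies $C^\varphi$ with the union of the strata $S_K$ such that $KG=\Gamma$. Fix such a $K$ with $S_K\neq\{0\}$. It is enough to prove that the part of $Y^\varphi$ lying over $S_K\setminus\{0\}$ is Tate.

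Put $H=K\cap G$ and $C'=N\git H$. The stratum $S_K$ is stable under scaling, so it has positive dimension. By Lemma \ref{slice}, $\dim C'<\dim C$. The group $K/H=\Gamma/G$ acts on $C'$. If we let it act trivially on $E_K$, the map $\sigma:E_K\times C'\to C$ is $\varphi$-equivariant.

Let $U$ be the open set on which $\sigma$ is smooth. It contains $E_K\times\{0\}$, and $U\times_CY$ is a $\varphi$-equivariant crepant resolution of $U$. Apply Proposition \ref{rigid} to the projection $U\to C'$. We get an equivariant crepant resolution $Y'\to C'$ to which $\varphi$ lifts. Restricting the isomorphism of that proposition to $E_K\times\{0\}$ and taking fixed points gives
\[
E_K\times_C Y^\varphi\ \simeq\ E_K\times (Y'_0)^\varphi .
\]
The right-hand side is Tate, by Lemma \ref{strata} and by the induction hypothesis for $(K,H,N)$. By (E), the part of $Y^\varphi$ over $S_K$ is Tate.

If $K\neq\Gamma$ then $0\notin S_K$, and we are done. If $K=\Gamma$ then $S_K=V^\Gamma$ and $E_K=V^\Gamma\times\Aut_\Gamma(N)$. In this case we restrict the displayed isomorphism to the Tate variety $(V^\Gamma\setminus\{0\})\times\Aut_\Gamma(N)$, and conclude in the same way.
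\end{proof}

\begin{corollary}
If $Y$ is a crepant resolution of $V\git G$, then the cycle class map $\CH^*(Y)\to H^*(Y,\Q)$ is an isomorphism.
\end{corollary}

\begin{proof}
The resolution is equivariant by Proposition \ref{rigid}. By Lemma \ref{BB}, Proposition \ref{reductive} and (M2), $M_c(Y)$ is a sum of powers of $\LL$. Since $Y$ is smooth, the assertion follows by duality.
\end{proof}

\subsection{Schubert and Brieskorn--Pham cones}

Let $\mathcal G$ be a connected semisimple group, with opposite Borel subgroups $B,B^-$ and maximal torus $T=B\cap B^-$. Let $X_w\subset\mathcal G/B$ be a Schubert variety. For $v\le w$ put
\[
C_v=X_w\cap B^-vB/B,\qquad U_v=X_w\cap vB^-B/B .
\]
By \cite[Lemma A4]{KL} there is a $T$-equivariant isomorphism $U_v\simeq (BvB/B)\times C_v$. The projection $p_v:U_v\to C_v$ is a smooth retraction, and its fibre over the point $v$ is $BvB/B$. A regular antidominant cocharacter of $T$ makes $C_v$ a normal cone with vertex $v$. We call it a \emph{Schubert cone}.

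\begin{proposition}\label{schubert}
Let $\pi:Y\to C_v$ be an equivariant crepant resolution, and let $\varphi\in T$ be an element of finite order which lifts to $Y$. Then $Y_0^\varphi$ is Tate.
\end{proposition}

\begin{proof}
We argue by induction on $\dim C_v$. The elements $\varphi\zeta$ satisfy the same hypothesis as $\varphi$. By Theorem \ref{cone} it is therefore enough to show that $Y^\varphi\setminus Y_0$ is Tate.

The complement of the vertex is stratified by the open Richardson varieties $R_u=C_v\cap BuB/B$, with $v<u\le w$. Pull $Y$ back along $p_v$ to $U=U_v\cap U_u$, and apply Proposition \ref{rigid} to $p_u:U\to C_u$. The fibre over the vertex is $U_v\cap BuB/B$, which is connected and contains $R_u$. We get an equivariant crepant resolution $Y'\to C_u$, a lift of $\varphi$ to $Y'$, and a $\varphi$-equivariant isomorphism $\pi^{-1}(R_u)\simeq R_u\times Y_0'$. Hence
\[
\pi^{-1}(R_u)^\varphi\simeq R_u^\varphi\times(Y_0')^\varphi .
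\]
The second factor is Tate by induction.

For the first factor, let $L=Z_{\mathcal G}(\varphi)^\circ$. The fixed locus of $\varphi$ in $BuB/B$ is the orbit of $u$ under $B\cap L$. Its fixed locus in $B^-vB/B$ is the orbit of $v$ under $B^-\cap L$. So $R_u^\varphi$ is either empty or an open Richardson variety in the flag variety of $L$. Such a variety is filtered by closed subsets with differences of the form $\Gm^a\times\A^b$ \cite{Deodhar}, so it is Tate.
\end{proof}

A \emph{Brieskorn--Pham cone} is a hypersurface $C=\{x_1^{a_1}+\dots+x_n^{a_n}=0\}$ with $n\ge3$ and $a_i\geq2$. The variable $x_i$ has weight $d/a_i$, where $d$ is the least common multiple of the $a_i$.

\begin{proposition}\label{pham}
If $Y\to C$ is an equivariant crepant resolution of a Brieskorn--Pham cone, then $M_c(Y_0)$ is a finite-dimensional Chow motive.
\end{proposition}

\begin{proof}
The resolution is an isomorphism over the smooth locus $C\setminus\{0\}$. So $Y^\zeta\setminus Y_0$ is obtained from $C\setminus\{0\}$ by setting some of the coordinates equal to zero. The substitution $x_i=y_i^{d/a_i}$ exhibits it as a finite quotient of a $\Gm$-torsor over a Fermat hypersurface of degree $d$. Fermat hypersurfaces have finite-dimensional motives \cite{SK,Kimura}. We conclude by Theorem \ref{cone}, (M1) and (M2).
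\end{proof}

\section{New cases of Wang's conjecture}

We say that $X$ is \emph{modelled on} a cone $C$ at a closed point $x$ if there are smooth morphisms $X\leftarrow U\to C$ and a point $u\in U$ which maps to $x$ and to the vertex. Thus $X$ has reductive quotient singularities if it is modelled at every point on a cone $V\git G$.

\begin{theorem}\label{main}
Let $X$ be a normal variety which is modelled, at each closed point, on a reductive quotient $V\git G$, a Schubert cone or a Brieskorn--Pham cone. Let $Y\to X$ and $Y'\to X$ be crepant resolutions.
\begin{enumerate}
\item For every closed point $x$, the motive $M_c(Y_x)$ is a finite-dimensional Chow motive. It is a sum of powers of $\LL$ if the model at $x$ is of one of the first two kinds.
\item $M_c(Y/X)\simeq M_c(Y'/X)$ in $\DM(X)$. In particular, the higher Chow groups $\CH^i(Y,j)$ and $\CH^i(Y',j)$ are isomorphic for all $i$ and $j$.
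\item If $X$ is projective, the Chow motives $h(Y)$ and $h(Y')$ are isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X\leftarrow U\to C$ be a model at $x$, with $U$ connected. Then $U\times_XY$ is a crepant resolution of $U$. By Proposition \ref{rigid}, $Y_x$ is the central fibre of an equivariant crepant resolution of $C$. So $M_c(Y_x)$ is a Chow motive by Lemma \ref{BB}. Part 1 now follows from (M2) and Propositions \ref{reductive}, \ref{schubert} and \ref{pham}, taking $\varphi$ trivial.

Part 1 applies to $Y'$ as well, so Theorem \ref{compare} gives the isomorphism in 2. The assertion on Chow groups follows from
\[
\CH^i(Y,j)=\Hom\big(\one_X,\,M_c(Y/X)(i)[2i-j]\big).
\]
Part 3 follows by taking the direct image to a point.
\end{proof}

\begin{corollary}\label{GIT}
Let $X$ be a projective variety which is the good quotient of a smooth variety by a reductive group or, more generally, the good moduli space of a smooth algebraic stack of finite type with affine diagonal. Then all crepant resolutions of $X$ have isomorphic Chow motives.
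\end{corollary}

\begin{proof}
By the slice theorems of Luna \cite{Luna1} and of Alper, Hall and Rydh \cite{AHR}, $X$ has reductive quotient singularities.
\end{proof}

\begin{examples}
Theorem \ref{main} applies to the crepant resolutions, whenever they exist, of the following varieties:
\begin{itemize}
\item moduli spaces of semistable representations of a quiver, for any dimension vector and any stability parameter;
\item moduli spaces of semistable vector bundles, parabolic bundles or principal bundles on a smooth projective curve;
\item varieties with toric singularities, or with generic determinantal, symmetric determinantal or Pfaffian singularities;
\item Schubert varieties in any flag variety $\mathcal G/P$, and varieties smooth over them.
\end{itemize}
In particular, Wang's conjecture holds for every flop $Y\to X\leftarrow Y'$ between smooth projective varieties whose base $X$ has reductive quotient singularities, whatever the dimension of the contracted loci.
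\end{examples}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, A Luna \'etale slice theorem for algebraic stacks, \emph{Ann. of Math.} 191 (2020).

\bibitem{BB} A.~Bia\l ynicki-Birula, Some theorems on actions of algebraic groups, \emph{Ann. of Math.} 98 (1973).

\bibitem{Bondarko1} M.~Bondarko, Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), \emph{J. K-Theory} 6 (2010).

\bibitem{Bondarko2} M.~Bondarko, Weights for relative motives: relation with mixed complexes of sheaves, \emph{Int. Math. Res. Not.} (2014).

\bibitem{BT} R.~Bott and C.~Taubes, On the rigidity theorems of Witten, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{dCM} M.~A. de Cataldo and L.~Migliorini, The Chow motive of semismall resolutions, \emph{Math. Res. Lett.} 11 (2004).

\bibitem{CD} D.-C. Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

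\bibitem{DL} J.~Denef and F.~Loeser, Germs of arcs on singular algebraic varieties and motivic integration, \emph{Invent. Math.} 135 (1999).

\bibitem{Deodhar} V.~Deodhar, On some geometric aspects of Bruhat orderings I, \emph{Invent. Math.} 79 (1985).

\bibitem{Elkik} R.~Elkik, Rationalit\'e des singularit\'es canoniques, \emph{Invent. Math.} 64 (1981).

\bibitem{FW} B.~Fu and C.-L. Wang, Motivic and quantum invariance under stratified Mukai flops, \emph{J. Differential Geom.} 80 (2008).

\bibitem{Gottsche} L.~G\"ottsche, On the motive of the Hilbert scheme of points on a surface, \emph{Math. Res. Lett.} 8 (2001).

\bibitem{Hebert} D.~H\'ebert, Structure de poids \`a la Bondarko sur les motifs de Beilinson, \emph{Compos. Math.} 147 (2011).

\bibitem{Hesselink1} W.~Hesselink, Desingularizations of varieties of nullforms, \emph{Invent. Math.} 55 (1979).

\bibitem{Hesselink2} W.~Hesselink, Concentration under actions of algebraic groups, in \emph{Lecture Notes in Math.} 867, Springer, 1981.

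\bibitem{Jannsen} U.~Jannsen, Motives, numerical equivalence, and semi-simplicity, \emph{Invent. Math.} 107 (1992).

\bibitem{Kaledin} D.~Kaledin, Derived equivalences by quantization, \emph{Geom. Funct. Anal.} 17 (2008).

\bibitem{KL} D.~Kazhdan and G.~Lusztig, Representations of Coxeter groups and Hecke algebras, \emph{Invent. Math.} 53 (1979).

\bibitem{Kimura} S.-I. Kimura, Chow groups are finite dimensional, in some sense, \emph{Math. Ann.} 331 (2005).

\bibitem{Kirwan} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{LLW} Y.-P. Lee, H.-W. Lin and C.-L. Wang, Flops, motives, and invariance of quantum rings, \emph{Ann. of Math.} 172 (2010).

\bibitem{Luna1} D.~Luna, Slices \'etales, \emph{M\'em. Soc. Math. France} 33 (1973).

\bibitem{Luna2} D.~Luna, Adh\'erences d'orbite et invariants, \emph{Invent. Math.} 29 (1975).

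\bibitem{MR} M.~McLean and A.~Ritter, The McKay correspondence for isolated singularities via Floer theory, \emph{J. Differential Geom.} 124 (2023).

\bibitem{PV} V.~Popov and E.~Vinberg, Invariant theory, in \emph{Algebraic Geometry IV}, Encyclopaedia Math. Sci. 55, Springer, 1994.

\bibitem{Riess} U.~Rie\ss, On the Chow ring of birational irreducible symplectic varieties, \emph{Manuscripta Math.} 145 (2014).

\bibitem{RZ} A.~Ritter and F.~\v Zivanovi\'c, Filtrations on quantum cohomology from the Floer theory of $\C^*$-actions, preprint, 2023.

\bibitem{SS} M.~Satriano and E.~Sundbo, $K$-equivalence and integral cohomology, arXiv:2601.22085.

\bibitem{SK} T.~Shioda and T.~Katsura, On Fermat varieties, \emph{T\^ohoku Math. J.} 31 (1979).

\bibitem{Sumihiro} H.~Sumihiro, Equivariant completion, \emph{J. Math. Kyoto Univ.} 14 (1974).

\bibitem{Vial} C.~Vial, Algebraic cycles and fibrations, \emph{Doc. Math.} 18 (2013).

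\bibitem{Wang} C.-L. Wang, $K$-equivalence in birational geometry, arXiv:math/0204160.

\bibitem{Wildeshaus} J.~Wildeshaus, Intermediate extension of Chow motives of Abelian type, \emph{Adv. Math.} 305 (2017).

\bibitem{roofs} A classification of simple $K$-equivalences by roof type, preprint, arXiv:2612.40882.

\end{thebibliography}
\end{footnotesize}

\end{document}
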